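# A polynomial-time classical algorithm for the attractive quantum N-body problem through Gaussian mixtures and a sliding coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground-state energy of self-gravitating bosons is a basic quantity in many-body quantum mechanics. Its large-N asymptotics are well understood, but the numerical methods used at finite N have no polynomial-time guarantee. We give a classical randomized algorithm that computes this energy to additive error ε in time polynomial in N and 1/ε. The particles may have different masses. Each pair may have its own Coulomb, Yukawa or other Gaussian-mixture attraction, with polynomially bounded parameters. No spectral gap, trial state or weak-coupling assumption is needed. The algorithm expands the Feynman–Kac measure into Gaussian components and runs a Gibbs sampler on the latent indicators. We prove rapid convergence by comparing the sampler with an equilibrium copy that advances by one imaginary-time step per sweep. The result allows one fixed attracting centre, and we show that three make the problem NP-hard.

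## 1. Introduction

Quantum particles held together by attractive forces model boson stars, weakly bound clusters and bound states formed by scalar exchange. Their binding energy is determined by the bottom of the spectrum, 𝓔(H), of

$$
H=-\sum_{i=1}^N\frac{\Delta_i}{2m_i}-\sum_{0\le i<j\le N}w_{ij}(|x_i-x_j|)\quad\text{on }L^2(\mathbb R^{3N}). \tag{1}
$$

Here $w_{ij}\ge0$, and $x_0=0$ is an optional fixed centre. The principal example is Newtonian attraction, $w_{ij}(r)=Gm_im_j/r$.

For equal masses, the order of growth of the gravitational energy goes back to Lévy-Leblond (1969). Hartree theory gives its leading term (Lieb and Yau, 1987; Lewin, Nam and Rougerie, 2014), and explicit bounds are available at finite N (Basdevant, Martin and Richard, 1990). These results do not give the energy of a specified system to a prescribed accuracy. For that one uses correlated Gaussian bases (Suzuki and Varga, 1998) or quantum Monte Carlo, neither of which has a polynomial bound on its cost for (1). We ask whether a polynomial-time algorithm exists.

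The absence of a sign problem does not answer this question. Zheng, Leng, Liu and Wu (2024) proved that estimating the ground energy of a Schrödinger operator on a cube, with smooth two-body potentials, is StoqMA-complete and hence NP-hard. General bosonic Hamiltonians are QMA-hard (Wei, Mosca and Nayak, 2010), as is the continuum electronic Coulomb problem (OpenAI, 2026).

The known tractable cases do not include (1). Convex potentials give log-concave path measures (Brascamp and Lieb, 1976), but the potential in (1) is not convex, and different clusterings of the particles can compete. The algorithms of Bravyi (2015) and Bravyi and Gosset (2017) concern ferromagnetic spin systems or require a guiding state. The latent weights used below are log-supermodular, but the recent algorithm of Liu and Yin (2026) for such weights takes time $\exp(\widetilde O(n^{1/3}))$ on n variables.

We answer the question affirmatively for all pair attractions that are Gaussian scale mixtures dominated by a Coulomb potential (Theorem 4.1). To our knowledge, no polynomial-time algorithm, classical or quantum, was previously known even for Newtonian attraction. We also obtain a fully polynomial randomized approximation scheme for Feynman–Kac integrals with finite Gaussian-mixture potentials (Theorem 3.3).

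Two lines of work are closest to the proof. Mukherjee and Varadhan (2020) represented the polaron path measure as a mixture of Gaussian measures indexed by a point process. Betz and Polzer (2023), Sellke (2024), and Bazaes, Mukherjee, Sellke and Varadhan (2023) developed the monotonicity properties of such mixtures. Sampling the terms of an expansion of this kind is the principle of diagrammatic Monte Carlo (Prokof'ev and Svistunov, 1998).

Separately, comparison with a translated solution is the sliding method of Berestycki and Nirenberg (1991). Spatial coupling likewise uses a favourable boundary to overcome metastability (Kudekar, Richardson and Urbanke, 2011; Hassani, Macris and Urbanke, 2012). Our main step is a quantitative sliding argument for the Gibbs sampler of the latent point process.

Section 2 collects the Gaussian facts we need. Section 3 presents the sampler and its guarantees, and Section 4 applies them to (1). Section 5 discusses their limits. All proofs are in the Supplementary Materials at the end of the article.

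## 2. Background

### 2.1. Gaussian-mixture potentials

**Definition 2.1 (Admissible attraction).** A function w on $(0,\infty)$ is *Q-admissible* if there is a nonnegative measure ν on $(0,\infty)$ such that

$$
w(r)=\int e^{-sr^2/2}\,\nu(ds)\le \frac Qr\qquad\text{for all }r>0 .
$$

We assume that $\nu((s,s'])$ can be computed to error ζ, for rational $0<s<s'$, in time polynomial in $Q,s',1/s,1/\zeta$ and the input length.

The identity

$$
\frac{e^{-\gamma r}}{r}=\int_0^\infty e^{-sr^2/2}\,\frac{e^{-\gamma^2/(2s)}}{\sqrt{2\pi s}}\,ds,\qquad\gamma\ge0,
$$

shows that Coulomb and Yukawa attractions of strength at most Q are admissible. So is a Gaussian well $ce^{-sr^2/2}$ with $0\le c\le Q\sqrt s$.

Throughout, real inputs are assumed computable to any number of bits in polynomial time. Polynomial dependence on their description length is left implicit.

### 2.2. Gaussian regression

Let $F=(f_1,\dots,f_m)$ and f be jointly centred Gaussian, possibly degenerate. With independent standard normal errors $e_j$, define

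$$
D(F)=\det(I+\operatorname{Cov}F),\qquad v(f\mid F)=\operatorname{Var}(f\mid f_1+e_1,\dots,f_m+e_m).
$$

An empty determinant equals one. The following facts are standard.

**Lemma 2.2.**

(a) $\mathbb E\prod_je^{-f_j^2/2}=D(F)^{-1/2}$, and $D(F,f)/D(F)=1+v(f\mid F)$.

(b) The variance $v(f\mid F)$ does not increase when variables are appended to F, or when the covariance of $(F,f)$ decreases in the positive semidefinite order.

(c) If $\operatorname{Cov}F'=\operatorname{Cov}F+\Gamma$ with $\Gamma\succeq0$, then $D(F)\le D(F')\le e^{\operatorname{tr}\Gamma}D(F)$.

### 2.3. The Feynman–Kac formula

Let W be bounded and continuous, let $H_W=-\frac12\Delta-W$, and let B be standard Brownian motion started at zero. Then $e^{-\beta H_W}$ has a nonnegative symmetric kernel, and

$$
(e^{-\beta H_W}f)(x)=\mathbb E\Big[e^{\int_0^\beta W(x+B(t))\,dt}f(x+B(\beta))\Big]; \tag{2}
$$

see Simon (2005). Its operator norm on $L^2$ is $e^{-\beta\mathcal E(H_W)}$.

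## 3. The latent Gaussian sampler

### 3.1. Model formulation

For $x\in(\mathbb R^d)^N$ and $a\in\mathbb R^N$, write $a\cdot x=\sum_ia_ix_i\in\mathbb R^d$. We first consider finite mixtures

$$
W(x)=\sum_{k=1}^Kc_k\,e^{-|a_k\cdot x|^2/2},\qquad c_k>0,\qquad\sum_kc_k\le C,\qquad|a_k|^2\le A, \tag{3}
$$

where $A,C\ge1$. The vectors $a_k$ are otherwise arbitrary. For $\beta\ge1$, put

$$
Z(\beta)=\mathbb E\exp\int_0^\beta W(B(t))\,dt,\qquad\mu=C\beta .
$$

Divide $[0,\beta]$ into T steps of length $\delta=\beta/T$. A *site* is a pair $u=(t,k)\in\{1,\dots,T\}\times\{1,\dots,K\}$. Its activity is $\lambda_u=\delta c_k$, so $\sum_u\lambda_u\le\mu$. For $0\le\theta\le1$, define

$$
Z_T(\theta)=\mathbb E\prod_{u=(t,k)}\Big(1+\theta\lambda_ue^{-|a_k\cdot B(t\delta)|^2/2}\Big). \tag{4}
$$

The process B consists of d independent copies of a standard Brownian motion b in $\mathbb R^N$. Set $g_{(t,k)}=\langle a_k,b(t\delta)\rangle$, so that

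$$
\operatorname{Cov}(g_{(t,k)},g_{(t',k')})=\delta\min(t,t')\langle a_k,a_{k'}\rangle .
$$

For a set ω of sites, write $g_\omega=(g_u)_{u\in\omega}$. Expanding (4) and applying Lemma 2.2(a) shows that

$$
\pi_\theta(\omega)=\frac{1}{Z_T(\theta)}\,D(g_\omega)^{-d/2}\prod_{u\in\omega}\theta\lambda_u \tag{5}
$$

is a probability distribution. Each occupied site acts as a noisy observation of the path.

By (4), $\pi_\theta$ is a mixture of product measures whose inclusion probabilities are at most $\lambda_u$. Hence

$$
\mathbb E_{\pi_\theta}2^{|\omega|}\le e^\mu,\qquad\mathbb E_{\pi_\theta}|\omega|^2\le\mu+\mu^2\le2\mu^2. \tag{6}
$$

### 3.2. Sampling the latent indicators

The full conditional odds that u is occupied are

$$
o_\theta(u,\omega)=\theta\lambda_u\big(1+v(g_u\mid g_{\omega\setminus\{u\}})\big)^{-d/2}. \tag{7}
$$

They increase with ω by Lemma 2.2(b), and they can be computed from two determinants. The sampler is as follows.

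1. Start from $Y=\varnothing$.
2. In one *sweep*, visit $t=T,T-1,\dots,1$ and, for each t, visit $k=1,\dots,K$.
3. At site $u=(t,k)$, compute $o=o_\theta(u,Y)$ and draw a fresh uniform variable U on $(0,1)$. Put u in Y if $U\le o/(1+o)$, and remove it otherwise.
4. Return Y after T sweeps.

**Theorem 3.1.** For every potential (3), every $\theta\in(0,1]$ and every T, the output satisfies

$$
\|\operatorname{Law}(Y)-\pi_\theta\|_{\rm TV}\le\frac{6\,dA\beta\mu^2\,\big(\mu+\log(TK)\big)}{T}.
$$

The proof compares Y with an equilibrium chain of slightly smaller activity. We initially place that chain entirely at nonpositive times, where the path seen by Y is pinned at zero, so the comparison holds trivially. Each sweep moves it one step forward. This movement changes the conditional odds by a factor close to one, which the smaller activity absorbs. After T sweeps the two time axes coincide, and Y contains an equilibrium sample with high probability.

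### 3.3. From samples to energies

The time discretization has polynomial cost.

**Proposition 3.2.** For $\varepsilon\in(0,1)$, there is an explicit $T_0$, polynomial in $d,N,A,C,\beta,1/\varepsilon$, such that $|\log Z_T(1)-\log Z(\beta)|\le\varepsilon$ for all $T\ge T_0$.

The usual reduction from counting to sampling (Jerrum, Valiant and Vazirani, 1986) then gives the normalizing constant.

**Theorem 3.3.** For $\varepsilon,\alpha\in(0,1)$, a classical randomized algorithm computes $\log Z(\beta)$ to error ε with probability at least $1-\alpha$. Its running time is polynomial in $d,N,K,A,C,\beta,1/\varepsilon$ and $\log(1/\alpha)$.

Recovering the energy requires no estimate on a spectral gap or on the overlap with a ground state.

**Proposition 3.4.** With $R=\sqrt{2\beta(\mu+\log(2dN))}$,

$$
0\le\log Z(\beta)+\beta\,\mathcal E(H_W)\le C+\log2+\frac{dN}{2}\log(2R).
$$

The right side divided by β is at most ε/2 for some β polynomial in $C,d,N,1/\varepsilon$. Estimating $-\beta^{-1}\log Z(\beta)$ to error ε/2 therefore proves the following.

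**Corollary 3.5.** For every potential (3), $\mathcal E(H_W)$ can be computed to error ε with probability at least $1-\alpha$, in time polynomial in $d,N,K,A,C,1/\varepsilon$ and $\log(1/\alpha)$.

## 4. Application to the attractive N-body problem

We now return to (1), defined through its quadratic form on $H^1(\mathbb R^{3N})$.

**Theorem 4.1.** Let $Q\ge N$. Suppose that $1/Q\le m_i\le Q$ for all i and that every $w_{ij}$ is Q-admissible. For $\varepsilon,\alpha\in(0,1)$, a classical randomized algorithm returns $\widehat{\mathcal E}$ such that

$$
\mathbb P\big(|\widehat{\mathcal E}-\mathcal E(H)|\le\varepsilon\big)\ge1-\alpha,
$$

in time polynomial in Q, $1/\varepsilon$ and $\log(1/\alpha)$. The same holds when Bose symmetry is imposed within any groups of identical particles.

In particular, the energy of N self-gravitating bosons with fixed mass and coupling can be computed in time polynomial in N and 1/ε. The theorem does not assume that the particles bind, or that $\mathcal E(H)$ is an eigenvalue. It follows from Corollary 3.5 and the next reduction, which removes the Coulomb singularities.

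**Proposition 4.2.** Under the assumptions of Theorem 4.1, one can construct a potential (3), with $d=3$, such that $|\mathcal E(H_W)-\mathcal E(H)|\le\varepsilon$. The construction time and the parameters $K,A,C$ are polynomial in Q and $1/\varepsilon$.

All the Gaussians in (3) are centred. Attraction alone would not suffice.

**Proposition 4.3.** Replace the fixed centre in (1) by three fixed centres, with couplings that may depend on the particle. Computing $\mathcal E(H)$ to error 1/5 is then NP-hard, even with equal masses, Gaussian attractions of unit width and polynomially bounded parameters.

## 5. Discussion

The ground energy of the quantum N-body problem with Gaussian-mixture attractions can be computed in classical polynomial time. The mixture representation makes the latent sampler monotone. Translation invariance in imaginary time then carries the effect of the pinned initial point across the whole path.

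The polynomial we obtain has high degree, and we make no claim of practical efficiency. The cost is polynomial in 1/ε and in the magnitudes of the parameters, rather than in their logarithms. The proof also uses positivity of the mixing measures and a path with one pinned and one free end. It therefore does not cover repulsive cores, fermions or thermal traces.

Natural next questions are whether the argument extends to the retarded attraction of the polaron and to relativistic kinetic energies, both of which have Gaussian-mixture representations.

## Supplementary Materials

### S.1. Proof of Lemma 2.2

Part (a) consists of the Gaussian integral and the Schur complement formula. Part (b) follows from the least-squares identity

$$
v(f\mid F)=\min_{z\in\mathbb R^m}\Big\{\operatorname{Var}\Big(f-\sum_jz_jf_j\Big)+|z|^2\Big\}.
$$

For (c), put $P=I+\operatorname{Cov}F\succeq I$. Then $D(F')/D(F)=\det(I+P^{-1/2}\Gamma P^{-1/2})$. This lies between 1 and $\exp\operatorname{tr}(P^{-1}\Gamma)\le e^{\operatorname{tr}\Gamma}$. ∎

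### S.2. Proof of Theorem 3.1

Set

$$
M=\lceil\log_2(2T^4K^2e^\mu)\rceil,\qquad\eta=\tfrac12d\delta A(M+1),\qquad\theta'=\theta e^{-\eta}.
$$

We couple Y with two chains that use the same scan order. The chain $X^+$ has parameter θ and starts from $\pi_\theta$. The chain $X^-$ has parameter θ′ and starts from $\pi_{\theta'}$. Their initial states are independent of all update variables, so each retains its initial law after every update.

**Step 1: the upper comparison.** Let $X^+$ use the same uniform variable as Y at every update. Since Y starts empty and (7) is increasing, $Y\subseteq X^+$ at all times. This is the usual monotone coupling (Holley, 1974).

**Step 2: the sliding coupling.** In sweep $j\in\{1,\dots,T\}$, put $\ell=T-j$ and interleave the updates as follows.

1. Update the sites of Y with times $T,\dots,T-\ell+1$.
2. For $t=T,\dots,\ell+1$ and $k=1,\dots,K$, update site $(t,k)$ of $X^-$ and site $(t-\ell,k)$ of Y with a common uniform variable.
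3. Update the sites of $X^-$ with times $\ell,\dots,1$.

Each single or paired update uses a fresh uniform variable. Both chains follow their prescribed scan, so their marginal dynamics are correct.

During this sweep, give each site $u=(t,k)$ of $X^-$ the *position*

$$
p(u)=\begin{cases}t-\ell&\text{if }u\text{ has been updated in this sweep},\\ t-\ell-1&\text{otherwise.}\end{cases}
$$

Because times are scanned in decreasing order, the map $(t,k)\mapsto(p(t,k),k)$ is always injective. The positions at the end of one sweep equal those at the start of the next.

Let $\mathcal G$ be the event that $|X^-|\le M$ immediately before each of its $T^2K$ updates. Stationarity, (6) and Markov's inequality give

$$
\mathbb P(\mathcal G^c)\le T^2Ke^\mu2^{-M}. \tag{8}
$$

We claim that, on $\mathcal G$, the following holds throughout:

$$
u=(t,k)\in X^-\ \text{ and }\ p(u)\ge1\quad\Longrightarrow\quad(p(u),k)\in Y. \tag{9}
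$$

Initially every position is $t-T\le0$, so (9) holds. The unpaired updates of Y occur beyond all current positions. The unpaired updates of $X^-$ concern sites whose positions are nonpositive both before and after the update. Neither kind affects (9).

Now consider a paired update of $u=(t,k)$ and $\bar u=(t-\ell,k)$. No site of $X^-$ currently maps to $\bar u$: the site u has not yet been updated, while $(t+1,k)$, if it exists, has been. To preserve (9), it is therefore enough to show that

$$
o_\theta(\bar u,Y)\ge o_{\theta'}(u,X^-). \tag{10}
$$

**Step 3: comparison of the odds.** Put $S=X^-\setminus\{u\}$, so that $|S|\le M$. For this calculation, count u as updated, with $p(u)=t-\ell$. For $q=(s,i)\in S\cup\{u\}$, let $\chi_q\in\{0,1\}$ indicate whether q is updated, and define

$$
f_q=\big\langle a_i,\,b((s+\chi_q)\delta)\big\rangle,\qquad h_q=\big\langle a_i,\,b(p(q)_+\,\delta)\big\rangle,
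$$

where $p_+=\max(p,0)$.

Updated sites have times at least t, and the others have times at most t. Hence, for $q'=(s',i')$,

$$
\min(s+\chi_q,\,s'+\chi_{q'})=\min(s,s')+\chi_q\chi_{q'} .
$$

On $S\cup\{u\}$ we thus have $\operatorname{Cov}f=\operatorname{Cov}g+\Gamma$, where $\Gamma_{qq'}=\delta\chi_q\chi_{q'}\langle a_i,a_{i'}\rangle$. This is a Gram matrix with trace at most $\delta A(M+1)$. By Lemma 2.2(a) and (c),

$$
1+v(f_u\mid f_S)=\frac{D(f_{S\cup\{u\}})}{D(f_S)}\le e^{\delta A(M+1)}\,\frac{D(g_{S\cup\{u\}})}{D(g_S)}=e^{\delta A(M+1)}\big(1+v(g_u\mid g_S)\big). \tag{11}
$$

Next put $L=\ell+1$, so that $s+\chi_q=p(q)+L$. For $p,p'\ge-L$,

$$
\min(p+L,\,p'+L)-\min(p_+,\,p'_+)=\min(p+L,\,p'+L,\,L).
$$

Therefore $\operatorname{Cov}f-\operatorname{Cov}h$ is the covariance matrix of the variables $\langle a_i,b(\min(p(q)+L,L)\,\delta)\rangle$. In particular, $\operatorname{Cov}h\preceq\operatorname{Cov}f$.

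We have $h_u=g_{\bar u}$, and $h_q=0$ whenever $p(q)\le0$. By (9) and injectivity, the remaining variables in $h_S$ are the variables g at distinct sites of $Y\setminus\{\bar u\}$. Lemma 2.2(b) gives

$$
v(g_{\bar u}\mid g_{Y\setminus\{\bar u\}})\le v(h_u\mid h_S)\le v(f_u\mid f_S). \tag{12}
$$

Since $\lambda_{\bar u}=\lambda_u$, equations (7), (11) and (12) imply

$$
o_\theta(\bar u,Y)\ge\theta e^{-\eta}\lambda_u\big(1+v(g_u\mid g_S)\big)^{-d/2}=o_{\theta'}(u,X^-).
$$

This proves (10), and hence (9).

**Step 4: closing the gap.** After the last sweep, $p(t,k)=t$. Thus $X^-\subseteq Y\subseteq X^+$ on $\mathcal G$. As there are TK sites,

$$
\begin{aligned}
\mathbb P(Y\ne X^+)&\le\mathbb P(\mathcal G^c)+\mathbb E\big[(|X^+|-|X^-|)\mathbf 1_{\mathcal G}\big]\\
&\le(TK+1)\,\mathbb P(\mathcal G^c)+\mathbb E_{\pi_\theta}|\omega|-\mathbb E_{\pi_{\theta'}}|\omega| .
\end{aligned}
$$

By (8) and the choice of M, the first term is at most $1/T$. By (5) and (6),

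$$
\frac{\partial}{\partial\log\theta}\,\mathbb E_{\pi_\theta}|\omega|=\operatorname{Var}_{\pi_\theta}|\omega|\le2\mu^2\qquad(0<\theta\le1).
$$

The difference of the two means is therefore at most $2\mu^2\eta=dA\beta\mu^2(M+1)/T$. Finally, $M+1\le5\mu+6\log(TK)$ and $dA\beta\mu^3\ge1$. Since $X^+$ has law $\pi_\theta$, the stated bound follows. ∎

### S.3. Proof of Proposition 3.2

Let $I=\int_0^\beta W(B(t))\,dt$, and let $I_T$ be the logarithm of the product in (4) at $\theta=1$. Both lie in $[0,\mu]$. Since $0\le z-\log(1+z)\le z^2/2$ for $z\ge0$,

$$
\Big|I_T-\delta\sum_{t=1}^TW(B(t\delta))\Big|\le\frac12\sum_u\lambda_u^2\le\frac{\mu^2}{2T}.
$$

Put $\rho=\varepsilon/(4\mu\sqrt{AdN})$. Let $\mathcal A$ be the event that, on each time step, every coordinate of B stays within ρ of its value at the right endpoint. The reflection principle gives

$$
\mathbb P(\mathcal A^c)\le2dNT\,e^{-\rho^2T/(2\beta)}.
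$$

The function W is $C\sqrt A$-Lipschitz. On $\mathcal A$, the Riemann sum therefore differs from I by at most $\mu\sqrt{AdN}\,\rho=\varepsilon/4$.

Both of the inequalities

$$
T\ge2\mu^2/\varepsilon,\qquad2dNT\,e^{\mu-\rho^2T/(2\beta)}\le\varepsilon/2
$$

hold for all T beyond a polynomial threshold. For such T, we have $|I_T-I|\le\varepsilon/2$ on $\mathcal A$. Since $Z(\beta)\ge1$,

$$
Z_T(1)\le e^{\varepsilon/2}Z(\beta)+\varepsilon/2\le e^\varepsilon Z(\beta).
$$

The same argument applies with the two quantities exchanged. ∎

### S.4. Proof of Theorem 3.3

Let $J=\lceil\mu\rceil$ and $\theta_j=j/J$. With the convention $0^0=1$,

$$
r_j:=\frac{Z_T(\theta_{j-1})}{Z_T(\theta_j)}=\mathbb E_{\pi_{\theta_j}}(1-1/j)^{|\omega|},\qquad\log Z_T(1)=-\sum_{j=1}^J\log r_j .
$$

Increasing θ by $1/J$ multiplies the factor indexed by u in (4) by at most $e^{\lambda_u/J}$. Hence $e^{-1}\le r_j\le1$.

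Choose a polynomially large $T\ge T_0$ for which the bound in Theorem 3.1 is at most $\varepsilon/(24J)$. One run of the sampler makes $T^2K$ updates. Each uses determinants of matrices of order at most TK, with polynomially bounded entries and eigenvalues at least one. Each update probability can thus be implemented to error $\varepsilon/(24JT^2K)$ in polynomial time. The implemented sampler is then within $\varepsilon/(12J)$ of its target in total variation.

For each j, average $(1-1/j)^{|Y|}$ over $\lceil72J^2\varepsilon^{-2}\log(2J/\alpha)\rceil$ independent runs with parameter $\theta_j$. Call the average $\hat r_j$. By Hoeffding's inequality and a union bound, with probability at least $1-\alpha$,

$$
|\hat r_j-r_j|\le\frac{\varepsilon}{6J}\qquad\text{for all }j.
$$

On this event, $|\hat r_j/r_j-1|\le\varepsilon/(2J)$, so $|\log\hat r_j-\log r_j|\le\varepsilon/J$. By Proposition 3.2, the estimate $-\sum_j\log\hat r_j$ is within 2ε of $\log Z(\beta)$. Replacing ε by ε/2 completes the proof. ∎

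### S.5. Proof of Proposition 3.4

Write $\mathcal E=\mathcal E(H_W)$, and note that $\mathcal E\le0$ because $W\ge0$.

For the lower bound, let $\Phi(x)=\mathbb E\exp\int_0^\beta W(x+B(t))\,dt$. Expanding the exponential writes Φ as a positive mixture of functions $\mathbb Ee^{-|Lx+G|^2/2}$, where L is linear and G is a centred Gaussian vector. If G has covariance Σ, such a function equals

$$
\det(I+\Sigma)^{-1/2}\exp\Big(-\tfrac12\big\langle Lx,(I+\Sigma)^{-1}Lx\big\rangle\Big).
$$

This is largest at $x=0$, so $\sup\Phi=Z(\beta)$. By (2), $\Phi(x)$ is the row integral of the nonnegative symmetric kernel of $e^{-\beta H_W}$. The Schur test gives $e^{-\beta\mathcal E}\le Z(\beta)$.

For the upper bound, let $\mathcal Q=[-R,R]^{dN}$. Let φ be the standard Gaussian density on $\mathbb R^{dN}$, which satisfies $\|\varphi\|_2\le1$. Bounding W by C during the first unit of time gives

$$
\begin{aligned}
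\mathbb E\Big[e^{\int_0^\beta W(B(t))dt};\,B(\beta)\in\mathcal Q\Big]
&\le e^C\big\langle\varphi,\,e^{-(\beta-1)H_W}\mathbf 1_{\mathcal Q}\big\rangle\\
&\le e^{C-\beta\mathcal E}(2R)^{dN/2}.
\end{aligned}
$$

The complementary event contributes at most $2dN\,e^{\mu-R^2/(2\beta)}=1$. The displayed bound is at least one, so $Z(\beta)\le2e^{C-\beta\mathcal E}(2R)^{dN/2}$. ∎

### S.6. Proofs of Proposition 4.2 and Theorem 4.1

Write $H=\mathcal K-V$, where $\mathcal K$ is the kinetic energy. Operator inequalities below are inequalities of quadratic forms. There are at most $Q^2$ pairs $i<j$.

Hardy's inequality in $\mathbb R^3$ gives $|x_i-x_j|^{-2}\le-4\Delta_j$. Each j belongs to at most N pairs with $i<j$, so

$$
\sum_{i<j}|x_i-x_j|^{-2}\le8Q^2\mathcal K. \tag{13}
$$

Since $Q/r\le(16Q^2r^2)^{-1}+4Q^4$, it follows that

$$
\tfrac12\mathcal K-V\ge-4Q^6. \tag{14}
$$

In particular, the form of H is closed and bounded below.

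**Removing narrow components.** Let $s_1=(512Q^9/\varepsilon)^2$. For an admissible w,

$$
\int_{s>s_1}e^{-sr^2/2}\,\nu(ds)\le e^{-s_1r^2/4}\,w(r/\sqrt2)\le\frac{2Q}{\sqrt{s_1}\,r^2}.
$$

Let $V_1$ retain only the components with $s\le s_1$, and set $H_1=\mathcal K-V_1$. By (13),

$$
0\le V-V_1\le\kappa\mathcal K,\qquad\kappa=16Q^3/\sqrt{s_1}<\tfrac12 .
$$

Consequently,

$$
H_1\ge H\ge H_1-\kappa\mathcal K=(1-2\kappa)H_1+2\kappa\big(\tfrac12\mathcal K-V_1\big).
$$

Using (14), $V_1\le V$ and $\mathcal E(H_1)\le0$, we obtain

$$
0\le\mathcal E(H_1)-\mathcal E(H)\le8\kappa Q^6=\varepsilon/4 .
$$

**Removing wide components.** Admissibility gives

$$
\nu((0,s])\le e^{1/2}\,w(s^{-1/2})\le2Q\sqrt s. \tag{15}
$$

Discard the components with $s\le s_0:=(\varepsilon/(8Q^3))^2$. The total potential changes by at most $2Q^3\sqrt{s_0}=\varepsilon/4$ in supremum norm.

**Discretizing the remainder.** Divide $(s_0,s_1]$ into polynomially many intervals of length at most $\varepsilon s_0/(8Q^3\sqrt{s_1})$. Move the mass of each interval to its right endpoint. We have $|\partial_se^{-sr^2/2}|\le1/s$, and (15) bounds the total mass over all pairs by $2Q^3\sqrt{s_1}$. The potential therefore changes by at most ε/4 in supremum norm.

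Compute nonnegative approximations to the interval masses with total absolute error at most ε/4, and discard zero terms. A perturbation changes the bottom of the spectrum by at most its supremum norm. The four errors thus sum to at most ε.

Finally, the substitution $y_i=\sqrt{m_i}\,x_i$ turns $\mathcal K$ into $-\frac12\Delta$. A component with parameter s for the pair $(i,j)$ takes the form in (3), with

$$
a=\sqrt s\,\big(m_i^{-1/2}\mathbf e_i-m_j^{-1/2}\mathbf e_j\big).
$$

Here $\mathbf e_i$ is a standard basis vector, and the first term is omitted when $i=0$. We may take $A=2Qs_1$ and $C=2Q^3\sqrt{s_1}+1$. This proves Proposition 4.2.

Applying Proposition 4.2 and Corollary 3.5, each with error ε/2, proves Theorem 4.1 without symmetry constraints. For the bosonic statement, replace any trial function ψ by the square root of the average of $|\psi|^2$ over permutations of identical particles. This symmetric function has the same norm and potential energy. By Cauchy–Schwarz, its kinetic energy is no larger. The bosonic and unrestricted infima therefore agree. ∎

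### S.7. Proof of Proposition 4.3

Take a graph on N vertices with $m\ge1$ edges and terminals 1, 2, 3. Among labellings of its vertices by $\{1,2,3\}$ that give terminal l the label l, let $c^*$ be the largest number of edges whose endpoints agree. Computing $c^*$ is the three-terminal cut problem, which is NP-hard (Dahlhaus et al., 1994).

Let $\phi(r)=e^{-r^2/2}$, and let R be the smallest positive integer with $(3Nm+m)\phi(R)\le1/8$. Place centres $z_1,z_2,z_3$ on a line with spacing 3R. Put $L_i=\{i\}$ for terminals and $L_i=\{1,2,3\}$ for the other vertices. Use the attraction

$$
V(x)=m\sum_{i=1}^N\sum_{l\in L_i}\phi(|x_i-z_l|)+\sum_{\{i,j\}\text{ an edge}}\phi(|x_i-x_j|).
$$

Each particle is within distance R of at most one centre. If some particle i is farther than R from every centre in $L_i$, then $V\le(N-1)m+m+1/8$. Otherwise the nearby centres define a valid labelling, and particles with different labels are at least R apart. In both cases $V\le Nm+c^*+1/8$, so

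$$
\mathcal E(H)\ge-Nm-c^*-1/8 .
$$

Conversely, an optimal labelling gives a configuration $x^*$ at the centres with $V(x^*)\ge Nm+c^*$. Set $\sigma=1/(16(3Nm+2m))$ and give every particle mass $3N/\sigma^2$. Take the positive trial function whose square is the normal density with mean $x^*$ and covariance $\sigma^2I$. Its kinetic energy is 1/8.

Since $\phi$ is 1-Lipschitz and $\mathbb E|x_i-x_i^*|\le2\sigma$, the expected attraction is at least $V(x^*)-2\sigma(3Nm+2m)=V(x^*)-1/8$. Hence

$$
|\mathcal E(H)+Nm+c^*|\le1/4 .
$$

An estimate of $\mathcal E(H)$ with error 1/5 determines the integer $c^*$. ∎

## References

Basdevant, J.-L., Martin, A. and Richard, J.-M. (1990). Improved bounds on many-body Hamiltonians I: Self-gravitating bosons. *Nuclear Phys. B* **343**.

Bazaes, R., Mukherjee, C., Sellke, M. and Varadhan, S. R. S. (2023). Effective mass of the Fröhlich polaron and the Landau–Pekar–Spohn conjecture. arXiv:2307.13058.

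Berestycki, H. and Nirenberg, L. (1991). On the method of moving planes and the sliding method. *Bol. Soc. Brasil. Mat.* **22**.

Betz, V. and Polzer, S. (2023). Effective mass of the polaron: a lower bound. *Comm. Math. Phys.* **399**.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* **22**.

Bravyi, S. (2015). Monte Carlo simulation of stoquastic Hamiltonians. *Quantum Inf. Comput.* **15**.

Bravyi, S. and Gosset, D. (2017). Polynomial-time classical simulation of quantum ferromagnets. *Phys. Rev. Lett.* **119**.

Dahlhaus, E., Johnson, D. S., Papadimitriou, C. H., Seymour, P. D. and Yannakakis, M. (1994). The complexity of multiterminal cuts. *SIAM J. Comput.* **23**.

Hassani, S. H., Macris, N. and Urbanke, R. (2012). Chains of mean-field models. *J. Stat. Mech.* P02011.

Holley, R. (1974). Remarks on the FKG inequalities. *Comm. Math. Phys.* **36**.

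Jerrum, M., Valiant, L. and Vazirani, V. (1986). Random generation of combinatorial structures from a uniform distribution. *Theoret. Comput. Sci.* **43**.

Kudekar, S., Richardson, T. and Urbanke, R. (2011). Threshold saturation via spatial coupling. *IEEE Trans. Inform. Theory* **57**.

Lévy-Leblond, J.-M. (1969). Nonsaturation of gravitational forces. *J. Math. Phys.* **10**.

Lewin, M., Nam, P. T. and Rougerie, N. (2014). Derivation of Hartree's theory for generic mean-field Bose systems. *Adv. Math.* **254**.

Lieb, E. H. and Yau, H.-T. (1987). The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics. *Comm. Math. Phys.* **112**.

Liu, J. and Yin, Y. (2026). Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.

Mukherjee, C. and Varadhan, S. R. S. (2020). Identification of the polaron measure I. *Comm. Pure Appl. Math.* **73**.

OpenAI (2026). QMA-hardness of continuum Coulomb energy with unit nuclear charges. Preprint, github.com/openai/math.

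Prokof'ev, N. and Svistunov, B. (1998). Polaron problem by diagrammatic quantum Monte Carlo. *Phys. Rev. Lett.* **81**.

Sellke, M. (2024). Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. Preprint.

Simon, B. (2005). *Functional Integration and Quantum Physics*, 2nd ed. AMS Chelsea.

Suzuki, Y. and Varga, K. (1998). *Stochastic Variational Approach to Quantum-Mechanical Few-Body Problems*. Springer.

Wei, T.-C., Mosca, M. and Nayak, A. (2010). Interacting boson problems can be QMA hard. *Phys. Rev. Lett.* **104**.

Zheng, Y., Leng, J., Liu, Y. and Wu, X. (2024). On the computational complexity of Schrödinger operators. arXiv:2411.05120.
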